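# The longest increasing subsequence of the skew Brownian permuton has Gaussian fluctuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The skew Brownian permutons form a two-parameter family of random fractal measures which contains the limits of Baxter, strong-Baxter and semi-Baxter permutations. We determine the fluctuations of the longest increasing subsequence of a permutation sampled from any of them, for all $(\rho,q)\in(-1,1)\times(0,1)$. Conditionally on the permuton, its length satisfies a central limit theorem, and its variance has the same order as its mean. These models are therefore not in the Tracy–Widom universality class of uniform permutations.

The reason is a microscopic localization, which we also prove. The permuton determines a set which contains almost all of the longest increasing subsequence, and only a constant times as many sample points. The proofs use no exact solvability. They rest on a strong confluence property for geodesics in the coalescent-walk process.

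## 1 Introduction

The longest increasing subsequence of a uniform permutation of size $n$ has length about $2\sqrt n$. Baik, Deift and Johansson [BDJ] proved that it fluctuates on the scale $n^{1/6}$, the cube root of its mean, according to the Tracy–Widom law.

Many constrained permutations look very different from uniform ones. Uniform Baxter permutations [BM], and uniform strong-Baxter and semi-Baxter permutations [Bor22], converge to members of the family of *skew Brownian permutons* [Bor23]. In this paper we prove the counterpart of the Baik–Deift–Johansson theorem for this family.

### 1.1 The skew Brownian permuton

Fix $\rho\in(-1,1)$ and $q\in(0,1)$. Let $\mathcal E=(X,Y)$ be a Brownian excursion of correlation $\rho$ and duration one in the non-negative quadrant. For $u\in(0,1)$, let $Z^{(u)}$ solve
$$dZ=\mathbf 1_{\{Z>0\}}\,dY-\mathbf 1_{\{Z\le0\}}\,dX+(2q-1)\,d\mathcal L^Z,\qquad Z(u)=0,\tag{1}$$
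where $\mathcal L^Z$ is the symmetric local time at zero. Set
$$f(t)=\operatorname{Leb}\big(\{u<t:Z^{(u)}(t)<0\}\cup\{u\ge t:Z^{(t)}(u)\ge0\}\big).$$
The skew Brownian permuton $\mu=\mu_{\rho,q}$ is the image of Lebesgue measure under $t\mapsto(t,f(t))$.

We use the following facts from [Bor23, Theorems 1.7 and 2.1, Lemma 3.2].

- Strong existence and pathwise uniqueness hold for (1), whether it is driven by the excursion or by a Brownian motion of correlation $\rho$.
- In the second case the solution is a skew Brownian motion of parameter $q$.
- Almost surely, for almost every $u<v$, we have $f(u)<f(v)$ if $Z^{(u)}(v)\le0$, and $f(u)>f(v)$ otherwise.

### 1.2 Motivations and statements of the main results

Given $\mu$, sample $n$ independent points from it, and let $\sigma_n$ be the permutation they induce. Write $\mathrm{LIS}(\sigma_n)$ for the length of its longest increasing subsequence.

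This quantity is studied both for its own sake and as a discretization of a directed Liouville quantum gravity (LQG) metric; see the survey [BFW]. It is $o(n)$ by [BGS]. In the degenerate case $\rho=1$, power-law bounds were proved in [BDG], and the exponent and a scaling limit were found in [ABBDS]. On one curve of parameters, the works [BG, BGW, BGSP] compute the exponent in related models of planar maps and permutations, and prove tightness of directed distances. That curve contains the Baxter and strong-Baxter parameters, but not the semi-Baxter ones.

All these results concern the first order. To our knowledge, the order and the law of the fluctuations were not known for any value of the parameters. Let
$$m_n=\mathbb E[\mathrm{LIS}(\sigma_n)\mid\mu],\qquad v_n=\operatorname{Var}(\mathrm{LIS}(\sigma_n)\mid\mu),$$
and let $\Phi$ be the standard normal distribution function.

**Theorem 1.1.** *For every $(\rho,q)\in(-1,1)\times(0,1)$,*
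$$\sup_{x\in\mathbb R}\left|\,\mathbb P\!\left(\frac{\mathrm{LIS}(\sigma_n)-m_n}{\sqrt{v_n}}\le x\;\middle|\;\mu\right)-\Phi(x)\right|\xrightarrow[n\to\infty]{}0\qquad\text{in probability.}$$
*Moreover, as $n\to\infty$, both $m_n/\mathbb E[\mathrm{LIS}(\sigma_n)]$ and $v_n/\mathbb E[\mathrm{LIS}(\sigma_n)]$ are tight in $(0,\infty)$.*

Thus the fluctuations have the order of the square root of the mean, and not of its cube root. The upper bound on the variance is a general fact about increasing subsequences. The lower bound comes from the next theorem, which we state for a Poisson sample.

**Theorem 1.2.** *Given $\mu$, let $\mathcal P_n$ be a Poisson process of intensity $n\mu$. For every $\varepsilon>0$ there is $C$ such that, for $n$ large, there is a set $S_n\subset[0,1]$, determined by $\mu$, with*
$$n\operatorname{Leb}(S_n)\le C\,\mathbb E[\mathrm{LIS}(\mathcal P_n)\mid\mu]$$
*and with the following property. With probability at least $1-\varepsilon$, every longest increasing subsequence of $\mathcal P_n$ has at least a fraction $1-\varepsilon$ of its points in $S_n\times[0,1]$.*

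In other words, one can name in advance a region such that the longest increasing subsequence takes a positive fraction of all the points falling there, and little else.

For the two families of [Bor22] we obtain the following.

**Corollary 1.3.** *Let $\tau_N$ be a uniform strong-Baxter, or a uniform semi-Baxter, permutation of size $N$. Given $\tau_N$, consider the LIS of its pattern on $n$ uniformly chosen positions, centred and normalized to variance one. If first $N\to\infty$ and then $n\to\infty$, its conditional law converges in probability to the standard normal law.*

Indeed, by [Bor22, Theorems 1.5 and 1.7], the conditional law of the pattern converges in distribution, as $N\to\infty$, to that of $\sigma_n$ given $\mu$.

We do not compute the growth exponent of $m_n$, and we do not prove that $v_n/m_n$ converges.

### 1.3 Outline of the strategy for the proofs

We view the LIS as a last passage value in the flow of (1), as explained in Section 2. We first take the driving process to be a Brownian motion, and prove three estimates.

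- **Confluence (Section 3).** Two geodesics which cannot be exchanged are separated by an *adapted* interface. An adapted path comes close to the origin in only about $\sqrt k$ out of $k$ time intervals. A geodesic needs many more intervals to collect its weight. So geodesics which stay close can be exchanged.
- **Near ties (Section 4).** A time interval which contributes to the optimum can rarely be avoided at a cost comparable to the sampling noise.
- **The environment seen from a geodesic (Section 5).** Events which are rare for a fixed time interval remain rare along the geodesic, uniformly over scales.

In Section 6 we transfer these estimates to the excursion. Going down the scales, we find that the geodesics of two independent samples use mostly the same intervals of bounded length. This gives the variance and Theorem 1.2. The martingale central limit theorem then gives Theorem 1.1. Three estimates on the flow are proved in Appendix A.

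Several ideas have precedents. Our interfaces are analogues of the competition interfaces of [FP]. Strong confluence for undirected random metrics appears in [MQ]. Modifying the environment to attract a geodesic is a central device in [GM]. The link between variance and overlap is a theme of [Cha], and the route from stabilization to a central limit theorem follows [KL]. Gaussian limits for the LIS were known in models confined near a deterministic line [BB, DJP]. Here the confinement is produced by the random permuton.

### 1.4 Notation

The constants $c,C>0$ may change from line to line. Unless stated otherwise, they depend only on $\rho$ and $q$. The *blocks* of an interval are its dyadic subintervals.

## 2 Flows, paths and last passage values

The goal of this section is to set up the model driven by a two-sided Brownian motion $W=(X,Y)$ of correlation $\rho$. We work with this model until the end of Section 5.

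### 2.1 The flow

For $I=[s,t]$, write $\Delta X$ and $\Delta Y$ for the increments over $I$, and set
$$x_-=\min_IX-X_s,\qquad x_+=Y_s-\min_IY,\qquad y_-=\min_IX-X_t,\qquad y_+=Y_t-\min_IY.$$
The *width* $w(I)$ is the largest of the four absolute values. It is subadditive under concatenation of intervals, and it bounds $|\Delta X|$ and $|\Delta Y|$.

We can start (1) from any point $(s,x)$, by following $Y$ or $-X$ until the solution reaches zero. By pathwise uniqueness, solutions which meet stay together. Let $\varphi_{s,t}(x)$ be the supremum, over rational $x'<x$, of the value at time $t$ of the solution started from $(s,x')$. For fixed $x$, this is a.s. the solution from $(s,x)$, because the law of skew Brownian motion is continuous in its starting point. We have the following properties.

- **(F1)** The map $\varphi_{s,t}$ is nondecreasing and left-continuous. It is a function of the increments of $W$ on $[s,t]$, compatible with time shifts and Brownian scaling. For $s<t<u$, a.s. $\varphi_{s,u}=\varphi_{t,u}\circ\varphi_{s,t}$.
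- **(F2)** The one-point motion is a skew Brownian motion:
$$\mathbb P(\varphi_{0,t}(x)\le y)=\Phi\Big(\tfrac{y-x}{\sqrt t}\Big)-(2q-1)\,\Phi\Big(-\tfrac{|x|+|y|}{\sqrt t}\Big).$$
- **(F3)** We have $\varphi_{s,t}(x)=x-\Delta X$ for $x\le x_-$, and $\varphi_{s,t}(x)=x+\Delta Y$ for $x>x_+$. Hence $\varphi_{s,t}$ maps $[x_-,x_+]$ into $[y_-,y_+]$, and $|\varphi_{s,t}(x)-x|\le2w$.

The *dual flow* $\psi_{s,t}$ is defined by
$$x\le\psi_{s,t}(y)\iff\varphi_{s,t}(x)\le y.$$
The formula in (F2) is invariant under $(x,y)\mapsto(-y,-x)$. It follows that $y\mapsto-\psi_{-t,-s}(-y)$ again satisfies (F1)–(F3), with driving process $t\mapsto(Y_{-t},X_{-t})$. We use only (F1)–(F3), so every statement below has a time-reversed version.

By (F1), finitely many flow lines together with $W$ form a Markov process. It is Feller by monotonicity and (F2). It has a continuous version, which is therefore strong Markov. Let $S(z)=z/q$ for $z\ge0$ and $S(z)=z/(1-q)$ for $z<0$. Then $S(\varphi_{0,t}(x))$ is a Brownian motion run at a speed bounded above and below. We will use the resulting hitting estimates freely.

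### 2.2 Paths and boundary value problems

Let $\Pi$ be a Poisson process of unit intensity on the time axis, independent of $W$. We fix a countable set of times containing all Poisson points and all deterministic times under consideration. Almost surely, (F1) and (F3) hold simultaneously for these times.

**Definition 2.1.** A *path* on $I$ is a real function $z$ of these times in $I$ such that $\varphi_{u,v}(z_u)\le z_v$ whenever $u<v$. It *collects* $u\in\Pi$ if $z_u=0$. Its *weight* is the number of points it collects. It *uses* a set $B$ if it collects a point of $B$.

Some path collects $u_1<\dots<u_j$ if and only if $\varphi_{u_i,u_{i+1}}(0)\le0$ for all $i$. So collected sets correspond to increasing subsequences.

For $I=[s,t]$, let $K_I(x,y)$ be the maximal weight of a path with $z_s=x$ and $z_t=y$. It equals $-\infty$ if $\varphi_{s,t}(x)>y$. A maximizing path is a *geodesic*. Put
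$$L(I)=\sup_{x,y}K_I(x,y),\qquad a(r)=\mathbb E\,L([0,r]).$$
Both $L$ and $a$ are monotone and subadditive. We record two elementary facts.

- **(P1)** The minimum and the maximum of two paths are paths, and the sum of the two weights is unchanged.
- **(P2)** A path which uses $I$ has $z_s\le x_+$ and $z_t\ge y_-$. Moreover $K_I(x_-,y_+)=L(I)$. Both claims follow from (F3).

A *problem* on $I$ is a pair $(F,G)$ of functions $\mathbb R\to\mathbb Z\cup\{-\infty\}$, bounded above, with $F$ nondecreasing and $G$ nonincreasing. The *value* of a path is $F(z_s)+\text{weight}+G(z_t)$, and $V=V(\Pi)$ is the optimal value. For $B\subset I$, let
$$g(B)=V(\Pi)-V(\Pi\setminus B),$$
and let $T(B)$ be the largest weight that an optimal path collects in $B$. If $V=-\infty$, both are zero.

We call $B$ *essential* if $g(B)>0$, that is, if every optimal path uses $B$. An essential point of $\Pi$ is *pivotal*.

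Optimizing before and after a subinterval $J$ gives a problem on $J$. It has the same $V$, and the same $g$ and $T$ on subsets of $J$. Its boundary data depend only on the increments of $W$ and the Poisson points outside $J$. We call this information *the outside of $J$*.

### 2.3 First estimates

Stopping when $L([0,t])$ first reaches $i$ shows that
$$\mathbb P(L([0,r])\ge i+j)\le\mathbb P(L([0,r])\ge i)\,\mathbb P(L([0,r])\ge j).$$
Hence, for $r\ge1$,
$$\mathbb P\big(L([0,r])\ge x\,a(r)\big)\le Ce^{-cx}.\tag{2}$$
By the Paley–Zygmund inequality, there is $C_0$ such that an interval $I$ of length $r\ge1$ is *standard* with probability at least $c$. This means that $L(I)\ge a(r)/2$, and that $X$ and $Y$ oscillate by at most $C_0\sqrt r$ on $I$. Splitting $[0,r]$ into $k\le r$ pieces then gives
$$\mathbb P\big(L([0,r])<a(r)/2k\big)\le(1-c)^k.\tag{3}$$

The next two lemmas are proved in Appendix A.

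**Lemma 2.2.** *For every $\theta\in(0,1/2)$, the probability that $\varphi_{0,t}$ is not constant on $[-x,x]$ is at most $C_\theta(x^2/t)^\theta$.*

**Lemma 2.3.** *There are $\beta>1/2$ and $\kappa\in(0,1/2)$ such that*
$$ck^{\beta}\le\frac{a(kr)}{a(r)}\le Ck^{1-\kappa}\qquad\text{for all }k,r\ge1.$$

Finally, fix $W$ and a problem on $I$ with $V>-\infty$. Put $D_uV=V(\Pi\cup\{u\})-V(\Pi)\in\{0,1\}$. Let $\mathcal F_u$ be generated by $W$ and $\Pi\cap(-\infty,u)$. The martingale representation for Poisson functionals [LP] reads
$$V-\mathbb E[V\mid W]=\int_Ip_u\,(\Pi(du)-du),\qquad p_u=\mathbb E[D_uV\mid\mathcal F_u]\in[0,1].\tag{4}$$
Every optimal path collects all pivotal points. So the Mecke formula gives
$$\mathbb E\Big[\int_{u>t}p_u\,du\;\Big|\;\mathcal F_t\Big]=\mathbb E\big[\#\{\text{pivotal points after }t\}\mid\mathcal F_t\big]\le\mathbb E[L(I)\mid W].\tag{5}$$
In particular
$$\operatorname{Var}(V\mid W)\le\mathbb E[L(I)\mid W].\tag{6}$$
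The same bound holds for $V(\Pi\setminus B)$, for any fixed $B$.

## 3 Confluence of geodesics

The goal of this section is to show that the boundary data hardly influence which sets are essential. Divide an interval $I$ of length $r$ into $k\le r$ equal *pieces*. Put
$$\Lambda=\lceil\sqrt k\,\log^5r\rceil.$$
We call $I$ *confluent* for this division if the following holds for all grid times $s<t$. Whenever two geodesics $z,z'$ on $[s,t]$ use at least $\Lambda$ common pieces,
$$K_{[s,t]}(z_s,z'_t)+K_{[s,t]}(z'_s,z_t)\ge K_{[s,t]}(z_s,z_t)+K_{[s,t]}(z'_s,z'_t).\tag{7}$$

**Proposition 3.1.** *The interval $I$ is confluent with probability at least $1-C/r$.*

*Proof.* Let $r$ be large, $\ell=r/k$ and $\omega=\sqrt\ell\log r$. Outside an event of probability $C/r$, all pieces have width at most $\omega$, and $|\Pi\cap I|\le2r$.

*Step 1: adapted paths.* Let $b$ be an adapted process indexed by the grid times, with values in $\mathbb R\cup\{+\infty\}$, such that $\varphi_{u,v}(b_u)\le b_v$. Call a piece $[u,v]$ a *contact* if $b_u\le\omega$ and $b_v\ge-\omega$.

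After a contact, $b$ stays above the flow line from $(v,-\omega)$. With conditional probability at least $c/\sqrt k$, this line exceeds $\omega$ throughout $[v+\omega^2,v+\omega^2+r]$. In that case there are at most $\log^2r+1$ further contacts. Hence $b$ has fewer than $\Lambda-1$ contacts with probability at least $1-e^{-c\log^2r}$.

*Step 2: interfaces.* Choose a grid time $s_1$, two points $u,u'\in\Pi\cap I$ before $s_1$, and an integer $0\le d\le2r$. Set $x=\varphi_{u,s_1}(0)$ and $x'=\varphi_{u',s_1}(0)$, and suppose that $x\le x'$. For grid times $v\ge s_1$, define
$$f_v=K_{[s_1,v]}(x,\cdot),\qquad f'_v=K_{[s_1,v]}(x',\cdot),\qquad h_v=f_v-f'_v\in[0,\infty].$$
Here $h_v=\infty$ wherever $f'_v=-\infty$. By (P1), $h_v$ is nonincreasing. Put
$$b_v=\inf\{\zeta:h_v(\zeta)\le d\}.$$

Along a geodesic from $(s_1,x')$, the function $f'$ increases by exactly the weight collected, while $f$ increases by at least that much. So $h$ is nondecreasing in time along such a geodesic. Similarly, it is nonincreasing along a geodesic from $(s_1,x)$.

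The first observation shows that $\varphi_{v,v'}(b_v)\le b_{v'}$ for $v<v'$. We specify $u,u'$ by their ranks in $\Pi\cap I$, so that $b$ is adapted. There are $O(r^4)$ choices. By Step 1, we may assume that each of these interfaces has fewer than $\Lambda-1$ contacts.

*Step 3: conclusion.* Let $z,z'$ be geodesics on $[s,t]$ which use $\Lambda$ common pieces. Let $s_1$ be the end of the first common piece, and let $u,u'$ be the last points they collect before $s_1$. We may lower both paths so that they follow the flow from these points until $s_1$. Then $z_{s_1}=x$ and $z'_{s_1}=x'$, and we may assume $x\le x'$. It suffices to prove (7) on $[s_1,t]$.

If it fails there, then $h_t(z_t)>d:=h_t(z'_t)$. By the monotonicity in time,
$$h_v(z_v)>d\ge h_v(z'_v)\qquad\text{for all grid times }v\in[s_1,t].$$
Therefore $z_v\le b_v\le z'_v$. By (P2), every common piece after $s_1$ is a contact of $b$. This contradicts Step 2. ∎

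**Corollary 3.2.** *Suppose that $I$ is confluent, and consider two problems on $I$ with the same Poisson points. Let $\mathcal S$ be the set of pieces essential for both. Let $B$ be contained in a member of $\mathcal S$ other than the first $\Lambda$ and the last $\Lambda$. If $B$ is essential for the first problem, then it is essential for the second.*

*Proof.* Suppose that $z'$ is optimal for the second problem and does not use $B$. Let $z$ be optimal for the first. Apply (7) before and after the piece containing $B$.

We get a path with the endpoints of $z$ which follows $z'$ on that piece, and a path with the endpoints of $z'$ which follows $z$ there. Their total weight is at least that of $z$ and $z'$. Both are therefore optimal for their respective problems. The first one does not use $B$, a contradiction. ∎

## 4 Near ties are rare

The goal of this section is to show that an interval which contributes to the optimum is usually essential by a wide margin. The margin is
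$$\delta(r)=r^{1/2-\kappa/4}.$$
By Lemma 2.3, it is polynomially larger than the sampling noise $\sqrt{a(r)}$.

We first show that a heavy path must visit both sides of the origin. Divide an interval of length $r$ into $k$ pieces of length $\ell=r/k\ge1$.

- A path *dips* if there is a grid time $t$ such that $z_t\le-\sqrt\ell$ and the path collects a point before $t-\ell$.
- It *rises* if there is a grid time $t$ such that $z_t\ge\sqrt\ell$ and it collects a point after $t+\ell$.

**Lemma 4.1.** *Let $\Xi$ be the largest weight of a path which fails to dip or fails to rise. Then $\mathbb E\,\Xi\le Ck^{-c}a(r)$.*

*Proof.* By time reversal it is enough to consider dips. Let $\eta=(\beta-1/2)/4$ and $j=\lceil k^{1-\eta}\rceil$, with $k$ large. Call a piece $J$ with left endpoint $s$ *good* if
$$\psi_{t,s}(w(J))\le-\sqrt\ell\qquad\text{for some grid time }t\in[s-j\ell,s].$$
Given $J$, the dual line fails to reach $-k^\eta\sqrt\ell$ within time $(j-1)\ell$ with probability at most $C(w(J)/\sqrt\ell+k^\eta)/\sqrt j$. Once it reaches this level, it is below $-\sqrt\ell$ at the next grid time, except with probability $Ce^{-ck^{2\eta}}$. Hence
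$$\mathbb E\sum_{J\text{ not good}}L(J)\le Ck^{1/2+2\eta}a(\ell)\le Ck^{-2\eta}a(r).$$

By (P2), a path which does not dip can use good pieces only within a window of $j+2$ consecutive pieces, starting with the first piece it uses. By (2) and Lemma 2.3, the expected maximum of $L$ over such windows is at most $C\log k\cdot a(j\ell)\le Ck^{-c}a(r)$. ∎

Next we show that allowing a path to end higher strictly improves its value. For a problem $(F,G)$ on $[0,r]$, let $F_s$ and $G_t$ be the induced boundary data on $[s,t]$.

**Lemma 4.2.** *There is $C_1$ such that the following holds with $h=C_1\delta(r)$. For each $s\in(0,r)$, with probability at least $1-Cr^{-2}$,*
$$F_s(z+h)>F_s(z)+\delta(r)\qquad\text{for all }z\in\big[y_-([0,s]),\,-h\big]\text{ with }F_s(z)>-\infty.$$

*Proof.* For $j\ge0$, let $s_j$ be the last time up to $s$ at which $X=X_s-j$. Let $E_j$ be the event that some $u_j\in\Pi\cap(s_{j+1},s_j)$ satisfies $\psi_{u_j,s}(-j)\ge0$, that is, $\varphi_{u_j,s}(0)\le-j$.

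By (F3), the dual line from $(s,-j)$ is at zero at time $s_j$. By the strong Markov property in reversed time, the events $E_j$ are independent and have the same positive probability. Choose $C_1$ large. With the stated probability, $y_-([0,s])\ge-r$, and any $\lfloor h\rfloor-3$ consecutive indices in $[0,r]$ include more than $\delta(r)$ indices for which $E_j$ occurs.

Take a path on $[0,s]$ ending at $z$. Consider the indices $j$ such that $z<-j-1$, $-j\le z+h$, and $E_j$ occurs. For these indices, $u_j>0$ and $y_-([u_j,s])>-j-1$. By (F3), the path is negative on $[u_j,s]$. The same holds for the flow line from $(u_{j'},0)$, for any such $j'>j$. So we can add all these points $u_j$ to the path and end at $z+h$. ∎

**Proposition 4.3.** *There is $c_1>0$ such that, for every deterministic problem on $J=[0,r]$ with $r\ge1$,*
$$\mathbb E\big[T(J);\;g(J)\le\delta(r)\big]\le Cr^{-c_1}a(r).$$

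*Proof.* Write $\delta=\delta(r)$, and let $r$ be large. Divide $J$ into $k$ equal intervals $J_i$, and each $J_i$ into $k^B$ pieces of length $\ell$. Let $\Xi_i$ be the variable of Lemma 4.1 for $J_i$. Fix the integer $B$ so large that $\sum_i\mathbb E\,\Xi_i\le Ca(r)/k$. Then take $k=\lceil r^{\kappa/(16B+16)}\rceil$.

*Step 1: anti-concentration.* Fix a time $t$ of the fine grid. Put $s=t-\ell/k$ and $\omega=\sqrt\ell/4$. With $x_+$ and $\Delta Y$ referring to $[s,t]$, let
$$U=\sup_{z>x_+}\big(F_s(z)+G_t(z+\Delta Y)\big)\le V.$$
Let $\mathcal A$ be the set of $\xi\in[-\omega,\omega]$ such that:

1. $F_s(z)+G_t(z-\xi)\ge U>-\infty$ for some $z\in[y_-([0,s]),-3\omega]$;
2. $F_s(z)+G_t(z-\xi)\le U+\delta$ for all $z\le-\omega$.

On the event of Lemma 4.2, the set $\mathcal A$ has diameter at most $h$. Indeed, suppose that $\xi'\ge\xi+h$ and that $z$ satisfies condition 1 for $\xi$. Then $z+\xi'-\xi$ violates condition 2 for $\xi'$.

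The set $\mathcal A$ depends only on the outside of $[s,t]$ and on the increments of $Y$ on $[s,t]$. Given these, $\Delta X$ is Gaussian with variance $(1-\rho^2)\ell/k$. So $\mathbb P(\Delta X\in\mathcal A)\le Ch\sqrt{k/\ell}+Cr^{-2}$.

Let $\Omega$ be the event that $\Delta X\notin\mathcal A$ and $w([s,t])\le\omega$ for all $k^{B+1}$ grid times, and that the time-reversed statements also hold. A union bound gives $\mathbb P(\Omega^c)\le Cr^{-\kappa/8}$.

*Step 2: intervals reached by flow lines.* Call $J_i$ *exposed* if some flow line started at time $0$ lies in $(-2w(J_i),2w(J_i)]$ at the left endpoint of $J_i$. Choose $\theta<1/2$ with $\theta+\beta>1$. We apply Lemma 2.2 to the dual flow, conditionally on $J_i$, and get
$$\mathbb E\sum_{J_i\text{ exposed}}L(J_i)\le Ck^{1-\theta}a(r/k)\le Ck^{1-\theta-\beta}a(r).$$

*Step 3: conclusion.* Suppose that $\Omega$ holds, $V>-\infty$ and $g(J)\le\delta$. Then some flow line $\tilde z$ started at time $0$ has value at least $V-\delta$. Let $z$ be an optimal path, and let $J_i$ be an interval which is not exposed. At its left endpoint, either $\tilde z>2w(J_i)$ or $\tilde z\le-2w(J_i)$.

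Consider the first case, and suppose that the restriction of $z$ to $J_i$ dips at time $t$. The line $\tilde z$ shows that $U\ge V-\delta$. So condition 2 holds for $\xi=\Delta X$. By (P2) and (F3),
$$y_-([0,s])\le z_s\le z_t+\Delta X\le-3\omega,$$
and $z$ does not use $[s,t]$. So the point $z_t+\Delta X$ satisfies condition 1. This contradicts $\Omega$.

In the second case, the time-reversed argument shows that the restriction of $z$ to $J_i$ does not rise. We conclude that
$$T(J)\le\sum_{J_i\text{ exposed}}L(J_i)+\sum_i\Xi_i.$$
Take expectations, and use (2) on $\Omega^c$. ∎

## 5 The environment seen from a geodesic

An optimal path uses a vanishing fraction of the small blocks. The goal of this section is to show that it nevertheless cannot concentrate on rare blocks. Throughout, we fix a deterministic problem on an interval $I_0$ of length $N$. No constant depends on this problem.

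### 5.1 Rare events along optimal paths

We need the following lemma, proved in Appendix A.

**Lemma 5.1.** *For every $\xi\ge1$ there is $p>0$ such that the following holds for large $r$, with $\omega=\xi\sqrt r$ and $m=\xi a(r)$. With probability at least $p$, an interval $I$ of length $r$ is a* trap, *meaning that*
$$K_I(\omega,-\omega)\ge2m,\qquad\text{and}\qquad K_I(x,y)\ge2m\ \text{ whenever }K_I(x,y)\ge0\text{ and }y<x+2\omega.$$

**Proposition 5.2.** *Let $r$ be a sufficiently large block length. For each block $J$ of length $r$, let $\Delta(J)$ be a random variable such that*
$$0\le\Delta(J)\le L(J)\mathbf 1_{\{T(J)>0\}},\qquad\mathbb E[\Delta(J)\mid\text{outside of }J]\le\varepsilon\,a(r).$$
*Then $\mathbb E\sum_J\Delta(J)\le C\sqrt\varepsilon\,a(N)$.*

*Proof.* For a block $I$, put
$$\xi(I)=\frac{w(I)}{\sqrt{|I|}}+\frac{L(I)}{a(|I|)}.$$
Let $J=J_0\subset J_1\subset\cdots$ be the ancestors of $J$. The variables $\zeta_0=\xi(J)$ and $\zeta_i=\xi(J_i\setminus J_{i-1})$ are independent, with uniformly exponential tails. By subadditivity and Lemma 2.3,
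$$\xi(J_j)\le C\sum_{i\le j}2^{-(j-i)/2}\zeta_i,\qquad\text{so}\qquad\sum_{i<j}\xi(J_i)\le C\sum_{i<j}\zeta_i.$$
We can therefore fix $\xi_0\ge1$ such that the event $N_j=\{\xi(J_i)>\xi_0\text{ for all }i<j\}$ has probability at most $4^{-4j}$.

Let $I$ be a block of length $R\ge r$, with induced boundary data $(F,G)$. Put $\omega=\xi_0\sqrt R$ and $m=\xi_0a(R)$. Let $H_I$ be the event that $F(\omega)+G(-\omega)>-\infty$ and
$$\sup_z\big(F(z)+G(z+2\omega)\big)\le F(\omega)+G(-\omega)+m.$$
This event depends only on the outside of $I$. It occurs if $T(I)>0$ and $\xi(I)\le\xi_0$, because $V$ then lies between the two sides, by (F3) and (P2).

Suppose that $H_I$ occurs and that $I$ is a trap. We claim that every optimal path collects at least $m$ points in $I$. Let it enter $I$ at $x$ and leave at $y$. If $y<x+2\omega$, the claim is part of the definition of a trap. Otherwise
$$F(x)+G(y)\le F(\omega)+G(-\omega)+m\le V-m,$$
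which again gives the claim.

An optimal path has weight at most $L(I_0)$, and being a trap is independent of $H_I$. Hence
$$\sum_{|I|=R}\mathbb P(H_I)\le C\,\frac{a(N)}{a(R)}.\tag{8}$$
For $I=I_0$ we redefine $H_I$ as the sure event, and (8) still holds.

If $\Delta(J)>0$, let $J_j$ be the first ancestor with $\xi(J_j)\le\xi_0$, or $I_0$ if there is none. Then $N_j\cap H_{J_j}$ occurs. By the Cauchy–Schwarz inequality and (2),
$$\mathbb E[\Delta(J);N_j\mid\text{outside of }J_j]\le\big(\varepsilon a(r)\big)^{1/2}\,\mathbb E[L(J);N_j]^{1/2}\le C\sqrt\varepsilon\,4^{-j}a(r).$$
A block of length $2^jr$ contains $2^j$ blocks of length $r$. Summing over $j$ with (8) gives the result. ∎

### 5.2 The loss at one scale

Let $\Pi'$ be an independent copy of $\Pi$. For a block $I$, the *hybrid* configuration is $\Pi^I=(\Pi\setminus I)\cup(\Pi'\cap I)$. The quantities $L$, $T$ and $g$ still refer to $\Pi$.

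Fix $\varepsilon_0=\min(\kappa/8,\,c_1/2)$. For a large block length $r$, put
$$R(r)=2^{\lceil\varepsilon_0\log_2r\rceil}\,r\asymp r^{1+\varepsilon_0}.$$
Let $I$ be a block of length $R=R(r)$. A block $J\subset I$ of length $r$ is *fragile* if at least one of the following holds:

- $g(J)\le\delta(r)$;
- $J$ is not essential for $\Pi^I$;
- $|\Pi\cap J|>2r$.

Divide $I$ into its $k=R/2r$ blocks of length $2r$, and let $\Lambda$ be as in Section 3. Let $\mathcal C_I$ be the event that $I$ is confluent for this division and for $\Pi'$. Define the *loss*
$$\Delta(I)=\mathbf 1_{\{T(I)>0\}}\min\Big\{L(I),\ \sum_{J\subset I\text{ fragile}}T(J)+L(I)\mathbf 1_{\mathcal C_I^c}+2\Lambda\max_{J'\subset I,\ |J'|=2r}L(J')\Big\}.\tag{9}$$

**Proposition 5.3.** *For all sufficiently large block lengths $r$ with $R(r)\le N$,*
$$\mathbb E\sum_{|I|=R(r)}\Delta(I)\le Cr^{-c}a(N).$$

*Proof.* By Proposition 5.2, it is enough to bound the expectation of $\Delta(I)$, given the outside of $I$, by $Cr^{-c}a(R)$.

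By Proposition 4.3, the blocks with $g(J)\le\delta(r)$ contribute at most $Cr^{\varepsilon_0-c_1}a(r)$. The blocks with more than $2r$ points contribute an exponentially small amount.

Suppose that $g(J)>\delta(r)$ but $J$ is not essential for $\Pi^I$. Then passing from $\Pi$ to $\Pi^I$ changes $V(\Pi)$ or $V(\Pi\setminus J)$ by more than $\delta(r)/2$. By (6) and Chebyshev's inequality, this happens for some $J\subset I$ with probability at most
$$C\,\frac Rr\,\frac{a(R)}{\delta(r)^2}\le Cr^{2\varepsilon_0-\kappa/2}\le Cr^{-\kappa/4}.\tag{10}$$
On this event, and on $\mathcal C_I^c$, we bound $\Delta(I)$ by $L(I)$. We then use (2) and Proposition 3.1.

Finally, the last term in (9) has expectation at most
$$C\sqrt k\,\log^6r\cdot a(r)\le Ck^{1/2-\beta}\log^6r\cdot a(R),$$
and $k\asymp r^{\varepsilon_0}$. ∎

## 6 Proofs of the main results

From now on $W_t=\sqrt n\,\mathcal E(t/n)$, and we consider the problem $F=G=0$ on $(0,n)$. By Section 1.1, its optimal value $L$ is the LIS of a Poisson sample of intensity $n\mu$. Put
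$$m=\mathbb E[L\mid W],\qquad v=\operatorname{Var}(L\mid W).$$
The law of the sample given $W$ depends only on $\mu$. So these are also the conditional mean and variance given $\mu$. Note that (4)–(6) are statements for fixed $W$, and remain valid.

### 6.1 From Brownian motion to the excursion

We use the standard description of the excursion [MS, Section 3; DW]. Choose linear coordinates in which the Brownian motion is standard, so that the quadrant becomes a cone. Let $u$ be the positive harmonic function of this cone vanishing on its boundary, and let $p$ be its degree of homogeneity. Put
$$e_t(z)=t^{-p-1}u(z)\,e^{-|z|^2/2t}.$$
On $[s,t]\subset(0,1)$, the excursion is Brownian motion started from Lebesgue measure, killed on leaving the cone, and weighted by a constant times $e_s(\mathcal E(s))\,e_{1-t}(\mathcal E(t))$.

In particular, for $\tau\in(0,1/2)$, the increments of $W$ on $[\tau n,(1-\tau)n]$ are absolutely continuous with respect to those of Brownian motion. After scaling, the density does not depend on $n$.

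For $t\le n/4$, integrating over $W_t$ shows that the increments on $[t,2t]$ have density at most $C(1+|W_{2t}-W_t|/\sqrt t)^p$. By (2), $\|L([t,2t])\|_2\le Ca(t)$ for $1\le t\le n/4$. The same holds near time $n$. Summing over dyadic $t$ with Lemma 2.3 gives
$$\|L\|_2\le Ca(n),\qquad\mathbb E\big[L((0,\tau n])+L([(1-\tau)n,n))\big]\le C+C\sqrt\tau\,a(n).\tag{11}$$
Together with (3), this shows that $L/a(n)$ and $m/a(n)$ are tight in $(0,\infty)$.

Let $k$ be a power of two. We call the $k$ blocks of length $n/k$ *cells*. All cells except the first and the last are *inner*. By (2), (11), Lemma 2.3 and absolute continuity,
$$\lim_{k\to\infty}\limsup_{n\to\infty}\frac{1}{a(n)}\,\mathbb E\max_{I\text{ cell}}L(I)=0.\tag{12}$$

Proposition 5.3 does not transfer directly. Given its outside, a cell of the excursion has a prescribed increment. We remove this constraint by finding two increments which the relevant paths do not feel.

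A path *passes above* a cell $[s,t]$ if $z_s>x_+$. It *passes below* the cell if $z_t<y_-$. Let $\mathcal W$ be the event that:

- every cell has $L(I)\le L/8$, and the same bound holds with $\Pi'$ in place of $\Pi$ on the left;
- $L\ge4\sqrt n$;
- any two paths of weight at least $3L/4$ both pass above some inner cell $A$, and both pass below some other inner cell $B$.

**Lemma 6.1.** *We have $\lim_{k\to\infty}\liminf_{n\to\infty}\mathbb P(\mathcal W)=1$.*

*Proof.* The first two conditions follow from (12), the tightness of $L/a(n)$, and Lemma 2.3.

For the third, (P1) shows that the minimum and the maximum of the two paths both have weight at least $L/2$. Choose a small dyadic $\tau$, and apply Lemma 4.1 on $[\tau n,(1-\tau)n]$ with a large fixed dyadic number of pieces. By (11) and absolute continuity, the following holds with probability close to one: the restriction to this interval of every path of weight at least $L/2$ both rises and dips.

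So the minimum is at least $\sqrt\ell$ at some grid time, and the maximum is at most $-\sqrt\ell$ at some grid time. If $k$ is large, then with high probability all cells have width less than $\sqrt\ell$. Take for $A$ the cell starting at the first of these times, and for $B$ the cell ending at the second. They are distinct by (F3). ∎

Fix $k$. Let $r_1$ be the largest block length with $R(r_1)\le n/k$. For $r\le r_1$, let $\mathcal D_r$ be the sum of the losses (9) over all blocks of length $R(r)$ contained in inner cells.

**Proposition 6.2.** *For every fixed $k$ and every $\eta>0$,*
$$\lim_{r_*\to\infty}\limsup_{n\to\infty}\mathbb P\Big(\mathcal W,\ \sum_{r_*\le r\le r_1}\mathcal D_r>\eta\,a(n)\Big)=0.$$

*Proof.* For distinct inner cells $A,B$, define a modified problem on $(0,n)$. Paths collect no points in $A$ or $B$, and they cross these cells according to the following rules.

- A path may cross $A$ from $x$ to $y$ if and only if $y>y_+(A)$ and $y\ge x+\Delta Y(A)$.
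- It may cross $B$ from $x$ to $y$ if and only if $x<x_-(B)$ and $y\ge x-\Delta X(B)$.

By (F3), these transitions are allowed in the true problem. Conversely, every path passing above $A$ and below $B$ obeys these rules. Let $\mathcal D_r^{A,B}$ be the total loss of the modified problem in the inner cells other than $A$ and $B$.

The modified problem involves neither the increments of $X$ on $A$ nor those of $Y$ on $B$. Consider the remaining increments on the inner cells. Under Wiener measure, given these increments, the total displacement over the inner cells has a non-degenerate Gaussian law. So their law under any Brownian bridge is absolutely continuous with respect to their law under Wiener measure.

Given its first and last cells, the excursion is a bridge conditioned on an event of positive probability. Hence the data of the modified problem are absolutely continuous with respect to a law $\mathbb Q$ under which the inner increments are Brownian and independent of the two end cells. After scaling, the density does not depend on $n$.

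Under $\mathbb Q$, we apply Proposition 5.3 in each inner cell other than $A,B$, conditionally on its outside. This gives
$$\mathbb E_{\mathbb Q}\sum_{r_*\le r\le r_1}\mathcal D_r^{A,B}\le Ck\,r_*^{-c}\,a(n).$$
There are finitely many pairs $(A,B)$. So it remains to check that $\mathcal D_r\le\sum_{A,B}\mathcal D_r^{A,B}$ on $\mathcal W$.

Let $J\subset I$ be fragile, and let $z$ be an optimal path which collects $T(J)>0$ points in $J$. We choose a second path $\tilde z$.

- If $g(J)\le\delta(r)$, take $\tilde z$ optimal for $\Pi\setminus J$.
- Otherwise, if $J$ is not essential for $\Pi^I$, take $\tilde z$ optimal for $\Pi^I$ and not using $J$ in that configuration.
- Otherwise take $\tilde z=z$.

On $\mathcal W$, both paths have $\Pi$-weight at least $3L/4$. So they pass above a common cell $A$ and below a common cell $B$. Neither cell contains $J$, since $z$ uses $J$. In the corresponding modified problem, $z$ and $\tilde z$ keep their optimality properties. Hence $J$ is fragile there, and $T(J)$ is unchanged.

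In the same way, $T(I)>0$ implies that $T(I)>0$ in some modified problem. The other terms in (9) do not depend on the problem. Since $x\mapsto\min\{L(I),x\}$ is subadditive, the inequality follows. ∎

We need one more observation at the top scale. Let $\tilde\Pi$ have the same law as $\Pi$ given $W$, in any coupling. Since $n\asymp r_1^{1+\varepsilon_0}$ for fixed $k$, the computation (10) gives
$$\mathbb P\big(\text{every block }J\text{ of length }r_1\text{ with }g(J)>\delta(r_1)\text{ is essential for }\tilde\Pi\big)\xrightarrow[n\to\infty]{}1.\tag{13}$$

### 6.2 Localization and the variance

**Proposition 6.3.** *For every $\varepsilon>0$ there is $r_*$ such that the following holds for large $n$, where $r_0$ is the block length in $[r_*,2r_*)$. With probability at least $1-\varepsilon$, every optimal path collects at least $(1-\varepsilon)L$ points in blocks of length $r_0$ which are essential for both $\Pi$ and $\Pi'$ and contain at most $2r_0$ points of $\Pi$.*

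*Proof.* Let $u$ be a point collected by an optimal path in an inner cell. For $r_0\le r\le r_1$, let $J_r$ and $I_r$ be the blocks of lengths $r$ and $R(r)$ containing $u$. The configurations $\Pi^{I_r}$ and $\Pi'$ induce two problems on $I_r$ with the same Poisson points. Let $\mathcal S_r$ be the set of blocks of length $2r$ in $I_r$ which are essential for both.

Call $u$ *safe at scale $r$* if:

- $J_r$ is not fragile;
- $\mathcal C_{I_r}$ occurs;
- $J_{2r}$ is not among the first $\Lambda$ or the last $\Lambda$ members of $\mathcal S_r$.

By (9), the path has at most $\mathcal D_r$ points in inner cells which are not safe at scale $r$.

Suppose that $u$ is safe at all scales, and that the event in (13) holds for $\Pi'$. Then $J_{r_1}$ is essential for $\Pi'$. Now let $r<r_1$, and assume that $J_{2r}$ is essential for $\Pi'$. Since $J_r$ is essential for $\Pi^{I_r}$, we have $J_{2r}\in\mathcal S_r$. By Corollary 3.2, $J_r$ is essential for $\Pi'$.

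By induction, $J_{r_0}$ is essential for $\Pi'$. It is not fragile, so it is also essential for $\Pi$ and contains at most $2r_0$ points. To conclude, first choose $k$ using (11) and Lemma 6.1. Then choose $r_*$ using Proposition 6.2. ∎

Write $\pi(J)=\mathbb P(J\text{ is essential}\mid W)$. This is a function of $\mu$.

*Proof of Theorem 1.2.* Apply Proposition 6.3 with $\varepsilon/2$. Let $S$ be the union of the blocks of length $r_0$ with $\pi(J)\ge\eta$, and put $S_n=S/n$. Since $\sum_J\pi(J)\le m$, we have $\operatorname{Leb}(S)\le r_0m/\eta$.

As a function of $(W,\Pi)$, choose an optimal path which collects as many points outside $S$ as possible. The expected number of these points lying in blocks essential for $\Pi'$ is at most $\eta\,\mathbb EL$. The others are controlled by Proposition 6.3. Since $L/a(n)$ is tight in $(0,\infty)$, the theorem follows on taking $\eta$ small. ∎

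**Corollary 6.4.** *The ratio $v/a(n)$ is tight in $(0,\infty)$.*

*Proof.* By (6), $v\le m$. For the lower bound, sum over the blocks $J$ of length $r_0$. The variables $\mathbb E[L\mid W,\Pi\cap J]-m$ are orthogonal projections of $L-m$, given $W$, onto mutually orthogonal subspaces.

On the event $\Pi\cap J=\emptyset$, which has probability $e^{-r_0}$, the variable associated with $J$ equals $-\mathbb E[g(J)\mid W]\le-\pi(J)$. Therefore
$$v\ge e^{-r_0}\sum_J\pi(J)^2=e^{-r_0}\,\mathbb E\big[\#\{J\text{ essential for both }\Pi\text{ and }\Pi'\}\mid W\big].$$
By Proposition 6.3 with $\varepsilon\le1/2$, the last count is at least $L/4r_0$ with probability at least $1-\varepsilon$. Since $\varepsilon$ is arbitrary and $L/a(n)$ is tight in $(0,\infty)$, the claim follows. ∎

### 6.3 The central limit theorem

By (4), given $W$, the variable $L-m$ is the final value of a martingale with jumps at most one. Its predictable quadratic variation is $Q=\int_0^np_u^2\,du$, and $\mathbb E[Q\mid W]=v$.

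**Proposition 6.5.** *We have $\mathbb E|Q-v|=o(a(n))$.*

*Proof.* Fix $k$. For a cell $I$, let $\tilde\Pi^I=(\Pi\cap I)\cup(\Pi'\setminus I)$. Let $N_I$ be the number of points of $\Pi\cap I$ which are pivotal for $\Pi$ but not for $\tilde\Pi^I$. Note that $\sum_IN_I\le L$.

Divide each inner cell into its blocks of length $r_1$, with the corresponding $\Lambda$. By absolute continuity, Proposition 3.1 applies to these cells. With probability tending to one, they are all confluent, and the event in (13) holds for every $\tilde\Pi^I$.

On this event, Corollary 3.2 applies with $B$ a single point. It shows that a point counted by $N_I$, for $I$ inner, lies either in a block with $g\le\delta(r_1)$ or in one of $2\Lambda$ exceptional blocks of $I$. There are at most $\mathcal D_{r_1}$ points of the first kind. The number of points of the second kind is $o(a(n))$ in probability, as at the end of the proof of Proposition 5.3. By (11), Lemma 6.1 and Proposition 6.2, we obtain
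$$\lim_{k\to\infty}\limsup_{n\to\infty}\frac1{a(n)}\,\mathbb E\sum_IN_I=0.\tag{14}$$

For $u\in I$, put
$$\tilde p_u=\mathbb E\big[D_uL(\tilde\Pi^I)\mid\mathcal F_u\big],\qquad Q_I=\int_I\tilde p_u^{\,2}\,du.$$
We use the Mecke formula and the symmetry between $\Pi$ and $\tilde\Pi^I$ to get
$$\mathbb E\Big|Q-\sum_IQ_I\Big|\le2\sum_I\int_I\mathbb E\big|D_uL(\Pi)-D_uL(\tilde\Pi^I)\big|\,du=4\,\mathbb E\sum_IN_I.$$

Given $W$, the variable $Q_I$ depends only on $\Pi\cap I$. So the $Q_I$ are conditionally independent. Averaging (5) over the Poisson points outside $I$ gives
$$\mathbb E[Q_I^2\mid W]=2\,\mathbb E\Big[\int_I\tilde p_t^{\,2}\int_{I\cap(t,\infty)}\tilde p_u^{\,2}\,du\,dt\;\Big|\;W\Big]\le2\,\mathbb E[L(I)\mid W]\;\mathbb E[Q_I\mid W].$$
The Mecke formula also gives $\sum_I\mathbb E[Q_I\mid W]\le m$. Hence
$$\mathbb E\Big|\sum_I\big(Q_I-\mathbb E[Q_I\mid W]\big)\Big|\le\Big(2\,\mathbb E\max_IL(I)\cdot\mathbb EL\Big)^{1/2}.$$
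Let $n\to\infty$ and then $k\to\infty$, using (12) and (14). ∎

*Proof of Theorem 1.1.* By Corollary 6.4 and Proposition 6.5, every subsequence has a further subsequence along which, almost surely,
$$v\to\infty\qquad\text{and}\qquad\mathbb E\big[\,|Q/v-1|\;\big|\;W\big]\to0.$$
We apply the martingale central limit theorem [JS, Chapter VIII] conditionally on $\mathcal E$. It states that the final values of martingales converge to a standard normal variable if their jumps tend uniformly to zero and their predictable quadratic variations tend to one in probability. So the law of $(L-m)/\sqrt v$ given $\mu$ converges in probability to the standard normal law.

It remains to fix the sample size. Let $L_j$ be the LIS of the first $j$ points of a single sequence of independent samples from $\mu$. Then $L=L_N$, where $N$ is an independent Poisson variable of mean $n$. By monotonicity and (11), $\|L_j\|_2\le Ca(j)$.

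For $i\le j$, choose uniformly a longest increasing subsequence of the first $j$ points. Then $L_j-L_i$ is at most the number of its points with index greater than $i$. Given $L_j$, this number is hypergeometric with mean $L_j(j-i)/j$. Since $a(j)/j\le2a(n)/n$ for $j\ge n$, we get
$$\mathbb E(L_N-L_n)^2\le C\Big(\frac{a(n)^2}{n}+\frac{a(n)}{\sqrt n}\Big)=o(a(n)),$$
where the last step uses Lemma 2.3.

So replacing $L_N$ by $L_n$ changes the variable, its conditional mean and its conditional standard deviation by $o(\sqrt{a(n)})$ in probability. Since $\mathbb EL_n\asymp a(n)$, both assertions of the theorem follow. ∎

## A Technical proofs

We prove here Lemmas 2.2, 2.3 and 5.1. The process $W$ is again a Brownian motion. Since $|\rho|<1$, it stays uniformly close to any given continuous curve from its starting point with positive probability.

*Proof of Lemma 2.2.* Let $U\le U'$ be the flow lines from $0$ and $1$. Then $M=S(U')-S(U)$ is a non-negative martingale. With positive probability, the interval $[0,1]$ has $x_+>1$ and arbitrarily small $|y_\pm|$. By (F3), $M_1$ is therefore not a.s. equal to $M_0$.

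Let $\tau$ be the first zero of $U$ after time $1$. Then $\mathbb E\,\tau^\theta<\infty$. By optional stopping and strict concavity,
$$\lambda:=\mathbb E\,(U'_\tau)^{2\theta}\le\mathbb E\,(M_1/M_0)^{2\theta}<1.$$
At time $\tau$, either the two lines have met or we see a rescaled copy of the initial configuration. Repeating the construction gives stopping times $\tau_j$ with
$$\mathbb E\,(U'_{\tau_j})^{2\theta}=\lambda^j,\qquad\mathbb E\,(\tau_{j+1}-\tau_j)^\theta=\lambda^j\,\mathbb E\,\tau^\theta.$$
The lines have met by time $\lim_j\tau_j$, and this time has a finite moment of order $\theta$. The same argument applies to the lines from $-1$ and $0$. We conclude by scaling and Markov's inequality. ∎

*Proof of Lemma 2.3.* *The upper bound.* Divide $[0,3r]$ into thirds. With probability at least $c$, the first and last thirds are standard, and the flow across the middle third sends $-C_0\sqrt r$ above $C_0\sqrt r$. By (P2), no path then uses both outer thirds. Hence $a(3r)\le(3-c)a(r)$, and we iterate this inequality.

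*A free reward.* Let $Z_t=\varphi_{0,t}(0)$. For $I=[s,t]$, put $\mathcal R(I)=K_I(Z_s,Z_t)\in[0,L(I)]$. This quantity is superadditive. By Lemma 2.2, fix an integer $M_0$ such that $\varphi_{0,M_0}$ is constant on $[-5,5]$ with probability at least $1/2$.

Let $M\ge3$ be an integer. Let $I$ start at time $s\ge r$ and consist of an interval $I_1$ of length $Mr$, followed by an interval $I_2$ of length $M_0r$. Consider the following three independent events.

1. We have $Z_s\in[-3\sqrt r,-2\sqrt r]$. By (F2), this has probability at least $c\sqrt{r/s}$.
2. We have $w(I_1)\le\sqrt r$ and $L(I_1)\ge a(Mr)/6$.
3. The flow across $I_2$ is constant on $[-5\sqrt r,5\sqrt r]$, and $L(I_2)\le4M_0a(r)$. This has probability at least $1/4$.

The second event has probability at least $c(M)>0$. To see this, require the middle third of $I_1$ to be standard. On the first third, require both coordinates of $W$ to stay within $\sqrt r/2$ of a segment with displacement $(C_0+1)\sqrt{Mr}\,(1,1)$. On the last third, require them to stay within $\sqrt r/2$ of the segment leading back to the starting point.

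On the three events, $\mathcal R(I_1)=0$ by (F3) and (P2). On the other hand, a path from $Z_s$ can collect $L(I_1)$ points and then merge with $Z$ during $I_2$. So $\mathcal R(I)\ge a(Mr)/6$.

Take $M=3$, and sum over of order $k$ disjoint intervals in $[0,kr]$. This gives $a(kr)\ge c\sqrt k\,a(r)$.

*Improving the exponent.* We can now fix $M$ such that $a(Mr)/6\ge(4M_0+1)a(r)$ for all $r\ge1$. On the three events we then have
$$\mathcal R(I)-\mathcal R(I_1)-\mathcal R(I_2)\ge a(r).$$
Put $b=M+M_0$. Let $\Sigma_i$ be the sum of $\mathcal R$ over the partition of $[0,b^jr]$ into intervals of length $b^ir$. By superadditivity, $\Sigma_i$ increases with $i$. Applying the last display at scale $b^ir$ gives
$$\mathbb E(\Sigma_{i+1}-\Sigma_i)\ge c\,b^{(j-i)/2}\,a(b^ir)\qquad\text{for }0\le i\le j-2.$$
So $u_j=a(b^jr)/(b^{j/2}a(r))$ satisfies $u_0=1$ and $u_j\ge c\sum_{i\le j-2}u_i$. Such a sequence grows exponentially, at a rate independent of $r$. This is the lower bound with some $\beta>1/2$. ∎

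*Proof of Lemma 5.1.* Divide $I$ into thirds.

*The middle third.* Split it into $2k$ pieces of length $\ell=r/6k$. Require the odd pieces to be standard, and require the flow across each even piece to send $C_0\sqrt\ell$ below $-C_0\sqrt\ell$. This has probability at least $c^k$.

By (P2) and Lemma 2.3, some path then collects at least $k\,a(\ell)/2\ge ck^\kappa a(r)$ points. Fix $k$ so that this is at least $2m$. For a large constant $D\ge\xi$, we conclude that with probability bounded below, the middle third has $L\ge2m$ and width at most $D\sqrt r$. From now on we measure positions in units of $\sqrt r$.

*The first third.* Let $P$ be the flow across it. We claim that, for $b\ge4D$ large, with positive probability there is $x_0\ge D$ such that
$$P(x_0)\le-D,\qquad P(x)\ge x-b\ \text{ for all }x,\qquad P(x)\ge x+2b\ \text{ for }x>x_0.$$
Let $\psi$ be the dual flow across the first half of this third, and put $x_0=\psi(0)$. By (F2) and Lemma 2.2, for small $\eta$ and large $b_0$ the following event has positive probability: $x_0\ge D$, the map $\psi$ is constant on $[-2\eta,2\eta]$, and this half has width at most $b_0$. On this event, the points $x\le x_0$ arrive at or below $-2\eta$, and all others arrive above $2\eta$.

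On the second half, require that neither coordinate of $W$ drops more than $\eta$ below its initial value. Require also that $\Delta X\in[D,2D]$ and $\Delta Y\ge3b$, where $b=2b_0+4D$. The claim now follows from (F3).

*The last third.* Let $P^*$ be the dual flow across it. By time reversal, with positive probability there is $y_0\le-D$ such that
$$P^*(y_0)\ge D,\qquad P^*(y)\le y+b\ \text{ for all }y,\qquad P^*(y)\le y-2b\ \text{ for }y<y_0.$$

Suppose that the three events occur. If $x\le x_0$ and $y\ge y_0$, then $K_I(x,y)\ge2m$ by (P2). This covers the pair $(\omega,-\omega)$.

For any other pair with $K_I(x,y)\ge0$, property (F3) gives $P(x)-2D\le P^*(y)$. It follows that $y-x\ge b-2D\ge2D\ge2\xi$. Hence $I$ is a trap. ∎
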